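# Artin representations of Heisenberg type and real zeros of Dedekind zeta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be an irreducible Artin representation of an arbitrary number field. Suppose that its projective image has an abelian normal subgroup with quotient of exponent $2$, $3$ or $4$. We prove that $\rho$ is automorphic, and so satisfies Artin's conjecture, provided that one Dedekind zeta function has no real zero in $(1/2,1)$. This class contains primitive representations of every prime dimension. When the quotient has order $3$, we prove without any hypothesis that the Artin $L$-function is holomorphic in a half plane $\operatorname{Re}s>\beta$ with $\beta<1$.

## 1 Introduction

Let $F$ be a number field and $\rho$ an irreducible Artin representation of $F$ of dimension $d>1$. Artin conjectured that $L(s,\rho)$ is entire. Langlands conjectured more precisely that $\rho$ corresponds to a cuspidal representation of $GL_d(\mathbb A_F)$. We consider these conjectures when the image of $\rho$ is solvable.

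For $d=2$ the solvable case is due to Langlands [11] and Tunnell [19]. Arthur and Clozel [1] treat, in every dimension, the representations induced from a character along a tower of cyclic extensions, and in particular those with nilpotent image. Further cases are obtained by Lapid [12], Ramakrishnan [15], Martin [13] and Wong [20].

The difficulty lies in cyclic descent. If the restriction of $\rho$ to a cyclic extension is irreducible and automorphic, then base change produces a candidate $\pi$ over $F$. At an inert place, however, it determines the Satake parameters of $\pi$ only up to roots of unity.

Calegari [2] meets this difficulty for certain $S_5$-extensions. He compares a Rankin–Selberg $L$-function with its Galois counterpart, and exploits the positivity of the quotient under the assumption that a Dedekind zeta function has no real zero in $(0,1)$. The comparison in section 4, and the role of real zeros in it, follow his idea.

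We add two things.

1. The required positivity holds in unbounded dimension for Weil representations of finite Heisenberg groups. An element of order $2$, $3$ or $4$ acting without fixed points has trace of absolute value $1$. Every other conjugacy class allowed by the descent has a larger trace (Proposition 3.2.1).
2. Zeros at $s=1/2$, which Dedekind zeta functions can have, do no harm. In their presence the set of exceptional places may be too large for Soundararajan's multiplicity one theorem [18]. We remove it by Cohen's idempotent theorem (Proposition 4.1.1), used in the way Kolountzakis and Lagarias [10] use it for tilings.

The main results are Theorem 2.2.1 and Theorem 2.2.3. **Theorem 2.2.1 is conditional.** We have not been able to remove the assumption on real zeros, so it does not settle the two conjectures unconditionally for these groups. It derives them from a small part of the Riemann hypothesis for a single Dedekind zeta function. Theorem 2.2.3 is unconditional. Neither theorem restricts the base field or the behaviour of $\rho$ at any place.

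**Notations.** The norm of a finite place $v$ is $q_v$. At an unramified place, $B_v$ is the conjugacy class of $\rho(\mathrm{Frob}_v)$ and $A_v$ is the Satake class of $\pi$. We say that $\pi$ *corresponds* to $\rho$ if $A_v=B_v$ for almost all $v$. Cuspidal representations are unitary, and $\omega_\pi$ is the central character of $\pi$. Galois characters are identified with Hecke characters of finite order. Complete $L$-functions are denoted by $\Lambda$, and $L^S$ is the product over the places outside $S$.

## 2 Main results

### 2.1 Fundamental assumptions

Let $G\subset GL_d(\mathbb C)$ be the image of $\rho$ and $Z$ its subgroup of scalars. Write
$$\overline G=G/Z=\mathrm{Gal}(M/F).$$
We consider two conditions.

- **I)** $\overline G$ has an abelian normal subgroup $V$ such that the exponent of $\overline G/V$ divides $3$ or $4$.
- **II)** $\zeta_M(\sigma)\ne0$ for $1/2<\sigma<1$.

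Let $\beta_M$ be the largest real zero of $\zeta_M$ in $(1/2,1)$, and put $\beta_M=1/2$ if there is none. Then $\beta_M<1$, and II) means that $\beta_M=1/2$.

The following is well known.

**Proposition 2.1.1.** *We have $\beta_{F'}\le\beta_M$ for every field $F\subset F'\subset M$. Every Artin $L$-function of $\mathrm{Gal}(M/F)$ is holomorphic and non-zero on the interval $(\beta_M,1)$.*

**[Proof]** The first statement holds because $\zeta_M/\zeta_{F'}$ is entire, by the Aramata–Brauer theorem.

Let $\lambda$ be a one-dimensional character of $\mathrm{Gal}(M/F')$. The zeta function of the field cut out by $\lambda$ is the product of the functions $L(s,\lambda^j)$, and each of them is holomorphic for $s\neq1$. Hence $L(s,\lambda)$ does not vanish on $(\beta_M,1)$. Brauer's induction theorem gives the second statement. ■

### 2.2 Main theorems

**Theorem 2.2.1.** *Assume I) and II). Then $\rho$ corresponds to a cuspidal representation of $GL_d(\mathbb A_F)$, and $\Lambda(s,\rho)$ is entire.*

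**Corollary 2.2.2.** *For the representations satisfying I), the conjectures of Artin and Langlands follow from the Riemann hypothesis for Dedekind zeta functions.*

**Theorem 2.2.3.** *Assume only that $\overline G$ has an abelian normal subgroup of index at most $3$.*

1. *$L(s,\rho)$ is holomorphic for $\operatorname{Re}s>\beta_M$.*
2. *If $\rho$ is primitive, there is a cuspidal representation $\pi$ of $GL_d(\mathbb A_F)$ such that*
$$\sum_{v:\,A_v\ne B_v}q_v^{-\sigma}<\infty\qquad\text{for all }\sigma>\beta_M .$$

### 2.3 Known results on automorphic representations

We use strong multiplicity one [9] and the following four facts. In (a) and (b), $F'/F$ is cyclic of prime degree and $\eta$ is a non-trivial character of $\mathrm{Gal}(F'/F)$.

**(a)** [1, Ch. 3, Th. 3.1, Th. 4.2] A cuspidal representation $\pi$ with $\pi\not\simeq\pi\otimes\eta$ has a cuspidal base change $\pi_{F'}$. For almost all $w\mid v$ its Satake class is $A_v^{f(w/v)}$. Every Galois invariant cuspidal representation over $F'$ arises in this way, and it determines $\pi$ up to a twist by a power of $\eta$.

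**(b)** [1, Ch. 3, §6] Let $\Pi$ be a cuspidal representation over $F'$ which is not Galois invariant. Then there is a cuspidal representation $\pi$ over $F$ with $L(s,\pi_v)=\prod_{w\mid v}L(s,\Pi_w)$ for almost all $v$.

**(c)** [6] If $\pi$ is cuspidal on $GL_d$ with $d>1$, then $\Lambda(s,\pi)$ is entire.

**(d)** [4, 8, 9, 14] If $\pi$ is cuspidal on $GL_d$, then $s(s-1)\Lambda(s,\pi\times\tilde\pi)$ is entire of order one. It is invariant under $s\mapsto1-s$ up to an exponential factor. The finite local factors are reciprocals of polynomials in $q_v^{-s}$ with constant term $1$. The archimedean part is a product of $d^2[F:\mathbb Q]$ factors $\Gamma_{\mathbb R}(s+\mu)$.

## 3 Heisenberg representations

### 3.1 Reduction by Clifford theory

We call $\rho$ *reduced* if $d>1$ and $\rho$ is not induced from a normal subgroup of prime index of $G$. Under I), let $r\in\{2,3\}$ be a prime such that $\overline G/V$ is an $r$-group, and let $N\subset G$ be the inverse image of $V$.

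**Proposition 3.1.1.** *Let $\rho$ be reduced and satisfy I).*

1. *$N\ne G$, the restriction $\rho|_N$ is irreducible, and $d$ is prime to $r$.*
2. *Suppose that $G/N$ is cyclic of order $m$ and is generated by $gN$. Then $g^m$ is a scalar and $|\operatorname{tr}g|=1$.*

**[Proof]** First we show that $\overline G$ has trivial centre. Otherwise take $z\in G$ whose image is central of prime order. Then $\eta(g)=[g,z]$ is a character of $G$ of the same prime order, and $z$ intertwines $\rho$ with $\rho\otimes\eta^{\pm1}$. So $\rho$ is induced from the kernel of $\eta$, which is excluded. Since $\overline G\neq1$, it follows that $V\ne\overline G$.

The group $\overline G$ acts on the Sylow $r$-subgroup of $V$ through an $r$-group. If this subgroup were non-trivial, it would meet the centre of $\overline G$. Hence $r\nmid|V|$.

Since $G/N$ is an $r$-group, $\rho$ is induced from a representation of a subgroup $H\supset N$ whose restriction to $N$ is irreducible [7, Th. 6.22]. A proper subgroup containing $N$ lies in a normal subgroup of index $r$. So $H=G$.

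Take $x\in N\setminus Z$. By Schur's lemma there is $x'\in N$ such that $[x,x']$ is a scalar different from $1$. Hence $\operatorname{tr}x=0$, and the orthogonality relation gives $d^2=|V|$. This proves 1).

It also shows that lifts $x_u\in N$ of the elements $u\in V$ form an orthogonal basis of $M_d(\mathbb C)$. Let $g$ be as in 2). An element of $V$ fixed by $g$ is central in $\overline G$, hence trivial. In particular the image of $g^m$ in $V$ is trivial.

Conjugation by $g$ permutes the lines $\mathbb Cx_u$, and it fixes only the line of scalars, on which it acts trivially. Its trace on $M_d(\mathbb C)$ is therefore $1$. This trace equals $|\operatorname{tr}g|^2$. ■

### 3.2 Rigidity of a conjugacy class

**Proposition 3.2.1.** *Let $m\in\{2,3,4\}$, let $r$ be its prime divisor, and let $d$ be prime to $r$. Let $A,B\in GL_d(\mathbb C)$ be such that*

- *$B^m$ is a scalar of absolute value one, and $|\operatorname{tr}B|=1$;*
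- *$A^r$ is conjugate to $B^r$, and $\det A=\det B$.*

*Then $|\operatorname{tr}A^k|\ge|\operatorname{tr}B^k|$ for all $k\ge1$. If $A$ is not conjugate to $B$, then $|\operatorname{tr}A|^2\ge2$.*

**[Proof]** After multiplying both matrices by one scalar of absolute value one, we may assume that $A^m=B^m=1$. Let $\zeta_n$ denote a primitive $n$-th root of unity. The ring $\mathcal O=\mathbb Z[\zeta_m]$ is $\mathbb Z$ or an imaginary quadratic order. So $|t|^2\in\mathbb Z$ for all $t\in\mathcal O$, and $\operatorname{tr}B$ is a unit of $\mathcal O$.

Since $A^r$ and $B^r$ are conjugate, the eigenvalues of $A$ and $B$ can be paired so that each quotient is an $r$-th root of unity. Hence
$$\operatorname{tr}A\equiv\operatorname{tr}B\pmod{(1-\zeta_r)\mathcal O}.\tag{3.2.1}$$
So $\operatorname{tr}A\ne0$, and $|\operatorname{tr}A|^2$ is a positive integer.

If $r\mid k$, then $\operatorname{tr}A^k=\operatorname{tr}B^k$. If $r\nmid k$, then $k\equiv\pm1\pmod m$, and
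$$|\operatorname{tr}A^k|=|\operatorname{tr}A|\ge1=|\operatorname{tr}B^k| .$$
This is the first statement.

Suppose that $|\operatorname{tr}A|=1$. By (3.2.1), $\xi=\operatorname{tr}A/\operatorname{tr}B$ is a unit congruent to $1$ modulo $1-\zeta_r$. In each of the three rings such a unit is an $r$-th root of unity.

Then $\operatorname{tr}A^k=\operatorname{tr}(\xi B)^k$ holds for $r\mid k$ and for $k\equiv\pm1\pmod m$, that is, for all $k$. So $A$ is conjugate to $\xi B$. The determinants give $\xi^d=1$, and hence $\xi=1$. ■

## 4 Comparison of Rankin–Selberg $L$-functions

### 4.1 The comparison

Let $\pi$ be a cuspidal representation of $GL_d(\mathbb A_F)$. Let $S$ be a finite set of places containing the archimedean places and those where $\pi$ or $\rho$ is ramified. For $v\notin S$ and $k\geq 1$ put
$$b(v,k)=|\operatorname{tr}A_v^k|^2-|\operatorname{tr}B_v^k|^2 .$$
Condition I) is not used in this section.

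**Proposition 4.1.1.** *Suppose that for all $v\notin S$ the eigenvalues of $A_v$ have absolute value one, and that $b(v,k)\ge0$ for all $k$.*

1. *$\sum_{v\notin S}b(v,1)q_v^{-\sigma}<\infty$ for $\sigma>\beta_M$.*
2. *If II) holds, then $b(v,1)=0$ for almost all $v$.*

The next two subsections give the proof.

### 4.2 Proof of the first statement

For $\operatorname{Re}s>1$ we have
$$R(s)=\frac{L^S(s,\pi\times\tilde\pi)}{L^S(s,\rho\otimes\overline\rho)}=\exp\Big(\sum_{v\notin S}\sum_{k\ge1}\frac{b(v,k)}{k}\,q_v^{-ks}\Big).\tag{4.2.1}$$
So $R$ is a Dirichlet series with non-negative coefficients, and it is meromorphic on $\mathbb C$.

By (d), the numerator is holomorphic for $\operatorname{Re}s>0$ apart from at most a simple pole at $s=1$. The denominator has a simple pole at $s=1$, because $\rho$ is irreducible. The representation $\rho\otimes\overline\rho$ factors through $\overline G$, so by Proposition 2.1.1 the denominator has no zero on $(\beta_M,1)$.

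Thus $R$ is holomorphic at every real point $\sigma>\beta_M$. By Landau's theorem its Dirichlet series converges for $\operatorname{Re}s>\beta_M$. The series inside the exponential in (4.2.1) is dominated by it coefficientwise, so it converges there as well. This proves 1).

It also shows that $R$ has neither zeros nor poles for $\operatorname{Re}s>\beta_M$.

### 4.3 Proof of the second statement

Now $\beta_M=1/2$. The *coset ring* of $\mathbb R$ is the Boolean algebra generated by the cosets of all subgroups of $\mathbb R$. We need two results of harmonic analysis.

- (Cohen [3]) Regard $\mathbb R$ as a discrete group. If the characteristic function of $X\subset\mathbb R$ is the Fourier–Stieltjes transform of a finite measure on the dual group, then $X$ lies in the coset ring.
- (Rosenthal [16], see also [10]) A member of the coset ring with no accumulation point in the usual topology is, up to a finite set, a finite union of progressions $t+h\mathbb Z$.

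Call a divisor on $\mathbb C$ *elementary* if it is a finite integral combination of points and of vertical progressions $s_0+ih\mathbb Z$ with $h>0$.

**1) The divisor of $R$ on the line $\operatorname{Re}s=1/2$ is elementary.**

For $t\in\mathbb R$ put $n(t)=-\operatorname{ord}_{s=1/2+it}R(s)$. Then
$$n(t)=\lim_{\varepsilon\to+0}\Big(-\varepsilon\,\frac{R'}{R}\big(\tfrac12+\varepsilon+it\big)\Big)
=\lim_{\varepsilon\to+0}\varepsilon\sum_{v,k}b(v,k)(\log q_v)\,q_v^{-k(1/2+\varepsilon)}\,q_v^{-ikt},$$
and the series converge by subsection 4.2.

Since $b(v,k)\ge0$, the function $n$ is a pointwise limit of positive definite functions, so it is positive definite. By Bochner's theorem for the discrete group $\mathbb R$, it is a Fourier–Stieltjes transform.

Its values are integers of absolute value at most $n(0)$. So the characteristic function of each level set $X_j=\{t\mid n(t)=j\}$ is a polynomial in $n$, and is again a Fourier–Stieltjes transform. By Cohen's theorem $X_j$ lies in the coset ring.

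For $j\ne0$ the set $X_j$ has no accumulation point, because $R$ is meromorphic. So Rosenthal's theorem applies to it. An intersection of progressions is a progression or has at most one point, and the claim follows by inclusion and exclusion.

**2) The complete quotient has an elementary divisor.**

Write
$$R^*(s)=\frac{\Lambda(s,\pi\times\tilde\pi)}{\Lambda(s,\rho\otimes\overline\rho)}=R(s)\,R_f(s)\,R_\infty(s),$$
where $R_f$ and $R_\infty$ come from the finite and the archimedean places of $S$. The divisor of $R_fR_\infty$ in $\operatorname{Re}s\ge1/2$ is elementary, by the shape of the local factors. The same holds for $R$, by subsection 4.2 and step 1). The functional equations show that the divisor of $R^*$ is invariant under $s\mapsto1-s$. Hence it is elementary on all of $\mathbb C$.

**3) Conclusion.**

The progression $s_0+ih\mathbb Z$ is the divisor of $1-x^{s_0-s}$ with $x=e^{2\pi/h}$. By (d) and Brauer's theorem, $R^*$ is a quotient of entire functions of order at most one. Hadamard's theorem therefore gives
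$$R(s)\,R_f(s)\,R_\infty(s)=e^{as}\,Q(s)\prod_{j=1}^{J}\big(1-x_j^{\,s_j-s}\big)^{e_j},$$
where $Q$ is a rational function, $x_j>1$ and $e_j\in\mathbb Z$.

Take logarithmic derivatives on a line $\operatorname{Re}s=c$ with $c$ large. The terms coming from $e^{as}$, $Q$ and $R_\infty$ tend to constants as $|\operatorname{Im}s|\to\infty$. For $R_\infty$ this follows from Stirling's formula, since its numerator and denominator have the same number of gamma factors.

The remaining terms are absolutely convergent series of the form $\sum_{y>1}c_y\,y^{-s}$. Fix $y>1$, multiply by $y^{s}$ and take the mean value on the line. We obtain
$$\sum_{v\notin S,\ q_v^k=y}b(v,k)\log q_v=0,$$
unless $y$ is a power of some $x_j$ or of a prime lying below $S$.

For each $j$, the powers of $x_j$ include powers of at most one prime. So the equality holds with $y=q_v$ for almost all $v$. All its terms are non-negative, and hence $b(v,1)=0$ for almost all $v$. ■

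## 5 Proofs of the main theorems

### 5.1 Cyclic descent

Let $\rho$ be reduced and satisfy I). Choose a subgroup $N\subset H_1\subset G$ of index $r$ in $G$. It is normal. Let $F_1/F$ be the corresponding cyclic extension. The restriction $\rho_{F_1}$ is irreducible by Proposition 3.1.1.

**Proposition 5.1.1.** *Suppose that $\rho_{F_1}$ corresponds to a cuspidal representation $\pi_1$.*

1. *There is a cuspidal representation $\pi$ over $F$ with $\pi_{F_1}=\pi_1$ and $\omega_\pi=\det\rho$.*
2. *If $G/N$ is cyclic, then $\pi$ satisfies the hypotheses of Proposition 4.1.1 for a suitable $S$. Moreover $b(v,1)\ge1$ whenever $v\notin S$ and $A_v\ne B_v$.*

**[Proof]** 1) By strong multiplicity one, $\pi_1$ is Galois invariant. So it descends to some $\pi$ by (a). The character $\omega_\pi^{-1}\det\rho$ becomes trivial over $F_1$, hence it is a character of $\mathrm{Gal}(F_1/F)$. A twist of $\pi$ by a character $\eta$ of this group multiplies $\omega_\pi$ by $\eta^d$. Since $r\nmid d$, a suitable twist has central character $\det\rho$.

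2) Enlarge $S$ so that, outside $S$, the relation in (a) and the correspondence between $\pi_1$ and $\rho_{F_1}$ both hold. If $v$ splits in $F_1$, then $A_v=B_v$.

If $v$ is inert, then $A_v^r=B_v^r$ and $\det A_v=\det B_v$. The Frobenius element lies outside $H_1$, so it generates the cyclic $r$-group $G/N$, whose order is $2$, $3$ or $4$. By Proposition 3.1.1 we can apply Proposition 3.2.1 to $A_v$ and $B_v$, and this gives the assertions. ■

### 5.2 Proof of Theorem 2.2.1

We prove the existence of $\pi$ by induction on $|\overline G|$, for all base fields at once and allowing $d=1$. The case $d=1$ is class field theory. Condition I) passes to subgroups and quotients of $\overline G$. Condition II) passes to the intermediate fields of $M/F$ by Proposition 2.1.1.

**1) The case where $\rho$ is not reduced.** Then $\rho$ is induced from an irreducible representation $\rho'$ of a normal subgroup $H$ of prime index. Since $\rho|_H$ is reducible, $H$ contains $Z$. The projective image of $\rho'$ is a quotient of $H/Z$, so by induction $\rho'$ corresponds to a cuspidal representation $\Pi$.

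As $\rho$ is irreducible, $\rho'$ is not $G$-invariant. By the Chebotarev density theorem $\Pi$ is not Galois invariant, and (b) gives the required $\pi$.

In the remaining cases $\rho$ is reduced. By induction $\rho_{F_1}$ corresponds to a cuspidal representation $\pi_1$. We take $\pi$ as in Proposition 5.1.1.

**2) The case where $G/N$ is cyclic.** By Proposition 4.1.1 we have $b(v,1)=0$ for almost all $v$. So $A_v=B_v$ for almost all $v$, by Proposition 5.1.1.

**3) The case where $G/N$ is not cyclic.** Let $H_2\ne H_1$ be another subgroup of index $r$ containing $N$. Let $F_2$ be its field and $\eta_2$ a non-trivial character of $G/H_2$. By induction $\rho_{F_2}$ corresponds to a cuspidal representation $\pi_2$.

Suppose that $\pi\simeq\pi\otimes\eta_2$. Base change to $F_1$ then shows that $\rho|_{H_1}$ is isomorphic to its twist by $\eta_2$. This is impossible, since $\rho|_{H_1\cap H_2}$ is irreducible. So $\pi_{F_2}$ is cuspidal.

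The base changes of $\pi_{F_2}$ and $\pi_2$ to $F_1F_2$ both correspond to $\rho_{F_1F_2}$. By (a), $\pi_{F_2}$ is a twist of $\pi_2$ by a character of order dividing $r$. The two representations have the same central character and $r\nmid d$, so $\pi_{F_2}=\pi_2$.

Hence $A_v=B_v$ for almost all $v$ whose Frobenius element lies in a subgroup of index $r$ containing $N$. A non-cyclic $r$-group is the union of its maximal subgroups, so this covers almost all $v$. The induction is complete.

Finally, for a suitable finite set $S$ we have
$$\Lambda(s,\rho)=\Lambda(s,\pi)\prod_{v\in S}\frac{L(s,\rho_v)}{L(s,\pi_v)} .$$
The functions $\Lambda(s,\pi)$ and $L(s,\pi_v)^{-1}$ are entire, and $L(s,\rho_v)$ is holomorphic for $\operatorname{Re}s>0$. So $\Lambda(s,\rho)$ is holomorphic for $\operatorname{Re}s>0$. The same holds for $\overline\rho$, and the functional equation shows that $\Lambda(s,\rho)$ is entire. ■

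### 5.3 Proof of Theorem 2.2.3

Induction of representations does not change the $L$-function. So, arguing as in the first case of subsection 5.2, we may replace $\rho$ by a non-trivial character, whose $L$-function is entire, or by a reduced representation. A primitive representation is already reduced.

Let $\rho$ be reduced. Then $G/N$ has order $r$, and $H_1=N$. The projective image of $\rho_{F_1}$ is abelian. By Proposition 3.1.1, no representation with abelian projective image is reduced. Repeated use of (b) therefore shows that $\rho_{F_1}$ corresponds to a cuspidal representation, without any use of II).

Take $\pi$ and $S$ as in Proposition 5.1.1, and put $E=\{v\notin S\mid A_v\ne B_v\}$. By the first statement of Proposition 4.1.1, $\sum_{v\in E}q_v^{-\sigma}$ converges for $\sigma>\beta_M$. This proves 2).

Furthermore
$$L^S(s,\rho)=L^S(s,\pi)\prod_{v\in E}\frac{\det(1-A_vq_v^{-s})}{\det(1-B_vq_v^{-s})}.$$
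The product converges absolutely for $\operatorname{Re}s>\beta_M$, and $L^S(s,\pi)$ is entire by (c). The omitted factors of $L(s,\rho)$ are holomorphic for $\operatorname{Re}s>0$. This proves 1). ■

## 6 Examples

### 6.1 Weil representations

Let $p$ be an odd prime, $V$ a symplectic space of dimension $2n$ over $\mathbb F_p$, and $H(V)$ its Heisenberg group. The Schrödinger representation of $H(V)$ extends to the Weil representation of $H(V)\rtimes Sp(V)$, of dimension $p^n$ [5].

Take a subgroup $C\subset Sp(V)$ of exponent $2$, $3$ or $4$. By Shafarevich's theorem [17], the solvable group $H(V)\rtimes C$ is a Galois group over every number field. The resulting Artin representations satisfy I).

### 6.2 Primitive representations of prime dimension

Let $n=1$ and $p\nmid|C|$. A subgroup of index $p$ in $V\rtimes C$ meets $V$ in a $C$-stable line. So $\rho$ is primitive whenever $C$ stabilizes no line. This happens in the following cases.

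| $C$ | condition on $p$ |
|---|---|
| cyclic of order $3$ | $p\equiv2\pmod3$ |
| cyclic of order $4$ | $p\equiv3\pmod4$ |
| quaternion of order $8$ | none |

The analogue of the first row for $p=2$ is Langlands' tetrahedral case. For $p=5$ the first row gives five-dimensional primitive representations of a group of odd order $375$.

The restriction on the exponent enters only through Proposition 3.2.1. For an element of order $5$ the traces lie in $\mathbb Z[\zeta_5]$, which has non-zero elements of absolute value less than one, so the proof of positivity fails.
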